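\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ind}{Ind}

\title{Characters and coadjoint orbits parametrize the primitive ideals of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

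\begin{document}

\begin{abstract}
We prove that every primitive ideal in the C*-algebra of a discrete nilpotent group is the kernel of exactly one character. For countable nilpotent groups we identify the ideals with the closed faces of the trace simplex. We deduce that Kirillov's orbit method, including the character formula and the topology, holds for every countable nilpotent group that has a Lie algebra in the sense of Lazard. We also show that the primitive quotients of all countable nilpotent groups are classified by ordered K-theory.
\end{abstract}

\maketitle

\section{Introduction}

This note settles two problems about discrete nilpotent groups that grew out of the work of Howe \cite{Howe} and of Carey and Moran \cite{CM}. The first is whether the characters of such a group $G$ correspond bijectively to the primitive ideals of $C^*(G)$. The second is whether the primitive ideal space is a space of coadjoint orbit closures, in analogy with the theorems of Kirillov \cite{Kirillov} and Brown \cite{Brown} for nilpotent Lie groups. We answer the first positively for all virtually nilpotent groups (Theorem \ref{thm:main}). We answer the second positively for $G=\exp\g$, where $\g$ is any countable Lie algebra over $\Z[1/c!]$ that is nilpotent of class at most $c$ (Theorem \ref{thm:orbit}).

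Howe treated finitely generated torsion free groups. Poguntke \cite{Poguntke} showed that primitive ideals are always maximal, so each is the kernel of some character, and the difficulty is uniqueness. Carey and Moran proved uniqueness for a large class of groups, which includes the finitely generated ones. For the latter, faithful characters vanish off the subgroup $G_f$ of elements with finitely many conjugates, but Carey and Moran also showed that this vanishing fails in general. The topology and the orbit method were studied further in \cite{BKM,TM,Kaniuth} under additional hypotheses. For instance, Tandra and Moran \cite{TM} assume that $G$ is torsion free and that the modulus of each character takes only the values $0$ and $1$. To our knowledge both problems have remained open without such hypotheses.

We start from an idea of Eckhardt and Gillaspy \cite{EG}. In a faithful irreducible representation of a finitely generated nilpotent group, $G_f$ generates a finite dimensional algebra. They use the vanishing of the trace off $G_f$, with crossed products and Fell absorption, to control the whole C*-algebra from this small piece. We show that the idea survives without finite generation if $G_f$ is replaced by the group of elements having a scalar power. This group generates a limit of finite dimensional algebras, and the trace vanishes off it in a uniform way (Lemma \ref{lem:vanish}). That is the source of both the topology and the character formula. Uniqueness of the character needs a separate ingredient, a mean ergodic theorem for conjugation.

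The same tools show that the classification theorem of \cite{EG} holds for all countable nilpotent groups. We record this at the end as Theorem \ref{thm:class}.

\section{Commutator and ergodic lemmas}

All groups are discrete. We write $[x,y]=xyx^{-1}y^{-1}$, and $\{1\}=Z_0(G)\leq Z_1(G)\leq\cdots$ for the upper central series. We use the following standard facts about nilpotent groups, for which \cite{Segal,Khukhro} are general references. The torsion elements form a locally finite normal subgroup. Roots are unique in the torsion free case. In the finitely generated case the torsion subgroup is finite, and subgroups satisfy the ascending chain condition.

\begin{lemma}\label{lem:comm}
Given $c,k,e\geq1$ there is $m\geq1$ such that, in every nilpotent group of class at most $c$,
\[
[g^k,x]^e=1\quad\Longrightarrow\quad [g^m,x]=[g,x^m]=1 .
\]
\end{lemma}

\begin{proof}
It suffices to treat the universal group $K$ of class at most $c$ with generators $g,x$ and relation $[g^k,x]^e=1$. Modulo torsion we have $(xgx^{-1})^k=g^k$, and hence $xgx^{-1}=g$. So $[K,K]$ is finite. The centralizers of $g$ and $x$ therefore have finite index, and we take $m=[K:Z_1(K)]$.
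\end{proof}

For a map $U$ from a group $\Gamma$ to another group, put $D_hU(g)=U(g)U(gh)^{-1}$. Following Leibman \cite{Leibman}, call $U$ \emph{polynomial of degree at most $d$} if $D_{h_0}\cdots D_{h_d}U\equiv1$ for all $h_0,\ldots,h_d\in\Gamma$. The maps $U_x(g)=gxg^{-1}$ satisfy
\begin{equation}\label{eq:derivative}
D_hU_x=U_{[x,h]} .
\end{equation}
Hence $U_x$ has degree at most $d$ on $\Gamma$ if $x\in Z_{d+1}(\Gamma)$. If $\Gamma$ is nilpotent of class $c$ and normal in a group $G$, then \eqref{eq:derivative} also shows that $U_x$ has degree at most $c$ on $\Gamma$ for every $x\in G$.

The next lemma is a relative of the convergence theorems of Walsh \cite{Walsh} and Zorin-Kranich \cite{ZK}. Its proof is an ultraproduct form of Walsh's induction.

\begin{lemma}\label{lem:ergodic}
Let $\Gamma$ be a countable group with a left F{\o}lner sequence $(F_n)$, and let $U$ be a polynomial map from $\Gamma$ to the unitary group of a Hilbert space $\mathcal H$. Then the averages $M_n(U)=|F_n|^{-1}\sum_{g\in F_n}U(g)$ converge strongly.
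\end{lemma}

\begin{proof}
We induct on the degree $d$, for all Hilbert spaces at once. If $d=0$ then $U$ is constant. Let $d\geq1$, and let $\mathcal K$ be the closed subspace of vectors $\xi$ for which $M_n(U)\xi$ converges. It is enough to show that $\eta_n=M_n(U)\xi$ tends to $0$ when $\xi\perp\mathcal K$.

Let $\omega$ be any free ultrafilter and let $\zeta$ be the weak limit of $M_n(U)^*\eta_n$ along $\omega$. Then $\langle\xi,\zeta\rangle=\lim_\omega\|\eta_n\|^2$, so we need only show that $\zeta\in\mathcal K$. For fixed $g$, the F{\o}lner condition lets us replace $F_n$ by $gF_n$ in the definition of $\zeta$. This gives
\begin{equation}\label{eq:dual}
U(g)\zeta=\operatorname*{w-lim}_{n\to\omega}\frac1{|F_n|}\sum_{h\in F_n}D_hU(g)\,\eta_n .
\end{equation}

Let $\mathcal H_\omega$ be the ultraproduct of the spaces $\ell^2(F_n;\mathcal H)$, formed with normalized counting measure. The unitaries $\bigoplus_{h\in F_n}D_hU(g)$ define a unitary $V(g)$ on $\mathcal H_\omega$. The map $V$ has degree at most $d-1$, because the defining identities pass to direct sums and ultraproducts. Let $\eta\in\mathcal H_\omega$ be given by the constant functions with values $\eta_n$. Let $P:\mathcal H_\omega\to\mathcal H$ be the contraction sending $(f_n)$ to the weak limit along $\omega$ of the means of the $f_n$.

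Now \eqref{eq:dual} reads $U(g)\zeta=PV(g)\eta$. So $M_k(U)\zeta=PM_k(V)\eta$, which converges by induction.
\end{proof}

\section{Main results}

\begin{definition}
We write $\Tr(G)$ for the compact convex set of \textbf{traces} on $G$, that is, positive definite class functions with value $1$ at the identity. We identify these with the tracial states of $C^*(G)$. The set $\Ch(G)$ of \textbf{characters} is the extreme boundary of $\Tr(G)$. For a trace $\sigma$ with GNS representation $\pi_\sigma$, put
\[
I_\sigma=\ker\pi_\sigma=\{a\in C^*(G):\sigma(a^*a)=0\}.
\]
For a unitary representation $\pi$ of $G$ and $N\leq G$, we write $C^*_\pi(N)$ for the C*-algebra generated by $\pi(N)$. If $N$ is normal, $G$ acts on it by conjugation. Ideals are closed and two-sided.
\end{definition}

Recall that $\tau$ is a character exactly when $\pi_\tau$ is a factor representation, and that $I_\tau$ is then prime. The first two lemmas are standard. The second is the Fell absorption argument of \cite[\S4]{EG}, with a normal subgroup in place of a central one.

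\begin{lemma}\label{lem:extend}
Let $\pi$ be a representation of an amenable group $G$ and let $N\trianglelefteq G$. Every $G$-invariant state on $C^*_\pi(N)$ extends to a tracial state on $C^*_\pi(G)$. In particular $C^*_\pi(G)$ has a tracial state.
\end{lemma}

\begin{proof}
The state extensions form a nonempty compact convex $G$-set. It has a fixed point, and a $G$-invariant state on $C^*_\pi(G)$ is tracial.
\end{proof}

\begin{lemma}\label{lem:fell}
Let $G$ be amenable, let $N\trianglelefteq G$, and let $\sigma\in\Tr(G)$ vanish off $N$. If a representation $\pi$ of $G$ annihilates $I_\sigma\cap C^*(N)$, then it annihilates $I_\sigma$.
\end{lemma}

\begin{proof}
Write $\prec$ for weak containment. The hypothesis says that $\pi|_N\prec\pi_{\sigma|_N}$. Since $G/N$ is amenable and induction preserves weak containment,
\[
\pi\prec\pi\otimes\lambda_{G/N}\cong\Ind_N^G(\pi|_N)\prec\Ind_N^G\pi_{\sigma|_N}\cong\pi_\sigma .\qedhere
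\]
\end{proof}

The following is our substitute for vanishing off $G_f$ (compare \cite[\S4]{CM}). It will matter that the exponent does not depend on the group.

\begin{lemma}\label{lem:vanish}
For $c\geq1$ and $0<\varepsilon\leq1$ there is $e\geq1$ with the following property. Let $G$ be nilpotent of class at most $c$, let $\pi$ be a representation of $G$, and let $N\trianglelefteq G$. Assume that every element of $\pi(N)$ commuting with $\pi(G)$ is scalar. If $\sigma$ is a $G$-invariant state on $C^*_\pi(N)$ and $x\in N$ satisfies $|\sigma(\pi(x))|\geq\varepsilon$, then $\pi(x)^e$ is scalar.
\end{lemma}

\begin{proof}
Replace $G$ by $\pi(G)$, and let $S$ be the group of scalars in $G$. By induction on $i$ we find an exponent $e_i(\varepsilon)$, depending only on $i,c,\varepsilon$, that works for $x\in N\cap Z_i(G)$. By hypothesis $e_1(\varepsilon)=1$ works.

Let $x\in N\cap Z_{i+1}(G)$ with $|\sigma(x)|\geq\varepsilon$, and let $g\in G$. Put $r=\lceil2/\varepsilon^2\rceil$ and $y=r^{-1}\sum_{j=0}^{r-1}g^jxg^{-j}$. By invariance of $\sigma$,
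\[
\varepsilon^2\leq|\sigma(y)|^2\leq\sigma(yy^*)\leq\frac1r+\max_{0<k<r}|\sigma([g^k,x])| .
\]
So $|\sigma([g^k,x])|\geq\varepsilon^2/2$ for some $0<k<r$. As $[g^k,x]\in N\cap Z_i(G)$, its $e_i(\varepsilon^2/2)$-th power lies in $S$.

Apply Lemma \ref{lem:comm} in $G/S$, and take a common multiple over the possible values of $k$. We obtain $m$, depending only on $i,c,\varepsilon$, such that $[g^m,x]$ is a scalar $\lambda$. Then $\sigma(x)=\sigma(g^mxg^{-m})=\lambda\sigma(x)$, so $\lambda=1$.

A second application of Lemma \ref{lem:comm}, now in $G$, gives $m'$ depending only on $c$ and $m$ with $[g,x^{m'}]=1$. Since $g$ was arbitrary, $x^{m'}$ is scalar. Put $e_{i+1}(\varepsilon)=m'$.
\end{proof}

We quote one result on simplicity. If $G$ is countable and FC-hypercentral, then every prime ideal of $C^*(G)$ is maximal \cite{Echterhoff}; the nilpotent case is in \cite{Poguntke}. Here FC-hypercentral means that every nontrivial quotient has a nontrivial finite conjugacy class. Virtually nilpotent groups and hypercentral groups have this property.

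\begin{theorem}\label{thm:main}
Suppose that $G$ is virtually nilpotent, or that $G=\bigcup_{n<\infty}Z_n(G)$. Then every prime quotient of $C^*(G)$ is simple and has a unique tracial state. Consequently $\tau\mapsto I_\tau$ is a bijection from $\Ch(G)$ onto $\Prim C^*(G)$.
\end{theorem}

\begin{proof}
Let $A=C^*_\pi(G)$ be prime. Suppose first that $G$ is countable, so that $A$ is simple and separable. In the first case let $\Gamma$ be a nilpotent normal subgroup of finite index, and in the second let $\Gamma=G$. Choose a transversal $L$ for $G/\Gamma$ and a left F{\o}lner sequence $(F_n)$ in $\Gamma$. Define contractions on $A$ by
\[
\Phi_n(a)=\frac1{|L||F_n|}\sum_{l\in L}\sum_{g\in F_n}\pi(lg)\,a\,\pi(lg)^* .
\]
Let $\rho$ be a representation of $A$. By \eqref{eq:derivative} and Lemma \ref{lem:ergodic}, $\rho(\Phi_n(a))$ converges strongly for $a\in\pi(G)$, and hence for all $a\in A$. The limit of the averages over $F_n$ commutes with $\rho\pi(\Gamma)$ by the F{\o}lner condition. So the limit of $\rho(\Phi_n(a))$ commutes with $\rho(A)$, and it is scalar if $\rho$ is irreducible.

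We now adapt a classical category argument for unique ergodicity (see \cite{Oxtoby}). Fix $a\in A$. On the Polish space $P(A)$ of pure states, the function
\[
f(\varphi)=\lim_n\varphi(\Phi_n(a))
\]
is a pointwise limit of continuous functions. By Baire's theorem it is continuous at some point $\varphi_0$. Let $\rho$ be any irreducible representation of $A$. Then $f$ is constant on the vector states of $\rho$. These are dense in $P(A)$ because $\rho$ is faithful \cite[3.4.1]{Dixmier}, so the constant is $f(\varphi_0)$. Thus $f$ is constant on $P(A)$.

By Choquet's theorem and dominated convergence, $\psi(\Phi_n(a))\to f(\varphi_0)$ for every state $\psi$. If $\psi$ is tracial, this says $\psi(a)=f(\varphi_0)$. So $A$ has at most one tracial state, and it has one by Lemma \ref{lem:extend}.

Now let $G$ be arbitrary and let $H_0\leq G$ be countable. Given a countable subgroup $H_k$, separability provides a countable set of nonzero elements of $C^*_\pi(H_k)$ that meets every nonzero ideal. For each pair $a,b$ from this set, use primeness to choose $g\in G$ with $a\pi(g)b\neq0$. Let $H_{k+1}$ be generated by $H_k$ and the chosen elements, and put $H=\bigcup_k H_k$. A nonzero ideal of $C^*_\pi(H)$ meets $C^*_\pi(H_k)$ nontrivially for large $k$, so $C^*_\pi(H)$ is prime. Hence $A$ is the closure of a directed union of simple unital subalgebras with unique trace, and it has the same two properties.

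Finally, if $\tau$ is a character then $I_\tau$ is maximal, hence primitive, and it determines $\tau$. Conversely, the unique trace on a primitive quotient is faithful. It is a character because the traces vanishing on a given ideal form a face of $\Tr(G)$.
\end{proof}

\begin{corollary}\label{cor:relative}
Let $G$ be nilpotent, let $C^*_\pi(G)$ be prime, and let $N\trianglelefteq G$. Then $C^*_\pi(N)$ has exactly one $G$-invariant state, and this state is faithful.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:main} with Lemma \ref{lem:extend}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} fails if the transfinite upper central series is one step longer. The example comes from a familiar product type symmetry of the CAR algebra.

Let $\Gamma=\bigoplus_{i\geq1}\Gamma_i$ with $\Gamma_i=(\Z/2)^{i+1}$. Let $u_i:\Gamma\to\{\pm1\}$ equal $-1$ exactly where the $i$-th component is $(1,\ldots,1)$, and put $w_n=\prod_{i>n}u_i$. Let $V$ be the group of functions $\Gamma\to\{\pm1\}$ that depend on finitely many coordinates. Let $G$ be the group of unitaries on $\ell^2(\Gamma)$ generated by $V$, $w_0$ and the translations. Elements of $V$ have the form $(-1)^q$ with $q$ a polynomial, so $V\leq\bigcup_nZ_n(G)$. Moreover $G/V$ is abelian.

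The C*-algebra generated by $G$ is the limit of the algebras
\[
B_n\otimes C^*(w_n)\cong B_n\oplus B_n,\qquad B_n=B(\ell^2(\Gamma_1\times\cdots\times\Gamma_n)).
\]
Since $w_n=u_{n+1}w_{n+1}$, each summand embeds in both summands at the next stage, so the limit is simple. It has two distinct traces, given for $a,b\in B_n$ by
\[
a+bw_n\mapsto\operatorname{tr}(a)\pm\operatorname{tr}(b)\prod_{i>n}(1-2^{-i}).
\]
\end{remark}

We turn to the topology. The main step is that pointwise convergence of characters forces convergence of norms.

\begin{theorem}\label{thm:strong}
Let $G$ be nilpotent, and let $\tau_n\in\Ch(G)$ converge pointwise to $\sigma\in\Tr(G)$. Then $\|\pi_{\tau_n}(a)\|\to\|\pi_\sigma(a)\|$ for all $a\in C^*(G)$.
\end{theorem}

\begin{proof}
Fix a free ultrafilter $\omega$. Put $A_n=C^*_{\pi_{\tau_n}}(G)$ and $G_n=\T\cdot\pi_{\tau_n}(G)$. The group ultraproduct $\Gamma=\prod_\omega G_n$ is nilpotent. It has a natural unitary representation $\pi$ in the C*-ultraproduct $\prod_\omega A_n$, which carries the trace $\varphi=\lim_\omega\tau_n$. We will show that $\varphi$ is faithful on $B=C^*_\pi(\Gamma)$.

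Let $T$ be the torsion subgroup of $\Gamma$, and let $S$ be the central subgroup given by scalar sequences. If $x=(x_n)$ and $\varphi(\pi(x))\neq0$, Lemma \ref{lem:vanish} gives a single $e$ such that $x_n^e$ is scalar for $\omega$-almost all $n$. Taking $e$-th roots of these scalars shows that $x\in ST$. Thus $\varphi\circ\pi$ vanishes off $ST$. By Lemma \ref{lem:fell}, it suffices to show that $\varphi$ is faithful on
\[
D=C^*_\pi(ST)=C^*_\pi(T).
\]

Let $H\leq T$ be finite. Representing sequences for its elements define $*$-homomorphisms $\C[H]\to A_n$, $a\mapsto a_n$, for $\omega$-almost all $n$. Since $\C[H]$ has finitely many ideals, almost all of these maps have the same kernel, and so they induce the same seminorm. As $T$ is locally finite, we get for every $a\in\C[T]$ that
\begin{equation}\label{eq:gap}
\pi(a)\neq0\quad\Longleftrightarrow\quad a_n\neq0\text{ for $\omega$-almost all }n .
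\end{equation}

Let $J_1,J_2$ be nonzero $\Gamma$-invariant ideals of $D$. Since $D$ is the limit of the algebras $\pi(\C[H])$, they contain nonzero elements $\pi(a)$ and $\pi(b)$ respectively, with $a,b\in\C[T]$. Simplicity of $A_n$ gives $g_n\in G_n$ with $a_ng_nb_ng_n^{-1}\neq0$ for almost all $n$. Put $g=(g_n)$. Then $agbg^{-1}\in\C[T]$, and \eqref{eq:gap} shows that $J_1J_2\neq0$.

By Zorn's lemma there is an ideal $I$ of $B$ that is maximal subject to $I\cap D=0$. By the previous paragraph $B/I$ is prime. Since $D$ embeds equivariantly in $B/I$, Corollary \ref{cor:relative} shows that the invariant state $\varphi|_D$ is faithful, as required.

The homomorphism $\rho:C^*(G)\to B$, $a\mapsto(\pi_{\tau_n}(a))$, satisfies $\varphi\circ\rho=\sigma$. Hence $\ker\rho=I_\sigma$ and $\|\pi_\sigma(a)\|=\lim_\omega\|\pi_{\tau_n}(a)\|$. This holds for every $\omega$.
\end{proof}

\begin{theorem}\label{thm:faces}
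Let $G$ be countable and nilpotent. Then $I\mapsto\{\sigma\in\Tr(G):\sigma(I)=0\}$ is a bijection from the ideals of $C^*(G)$ onto the closed faces of $\Tr(G)$. Thus a set of characters corresponds to a closed subset of $\Prim C^*(G)$ if and only if it is the extreme boundary of a closed face.
\end{theorem}

\begin{proof}
The map is injective by Theorem \ref{thm:main}. For a closed face $F$ put $I_F=\bigcap_{\sigma\in F}I_\sigma$. By the Krein--Milman theorem, it remains to show that every character $\tau$ with $I_F\subseteq I_\tau$ lies in $F$.

Write $Z_i=Z_i(G)$ and
\[
F_i=\{\sigma\in F:\sigma=\tau\text{ on }Z_i\}.
\]
A trace whose restriction to $C^*(Z_i)$ is dominated by a multiple of $\tau$ defines an invariant state on $C^*_{\pi_\tau}(Z_i)$. It then equals $\tau$ on $Z_i$ by Corollary \ref{cor:relative}. So $F_i$ is a closed face. We show by induction that $I_{F_i}\subseteq I_\tau$, and in particular that $F_i\neq\emptyset$. When $Z_i=G$ this gives $\tau\in F$. The case $i=0$ is our assumption.

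Suppose that $I_{F_i}\subseteq I_\tau$. Then $I_\tau$ is in the closure of the set of kernels of extreme points of $F_i$. Since $\Prim C^*(G)$ is second countable, there are characters $\tau_n\in F_i$ with $I_{\tau_n}\to I_\tau$. We may assume that $\tau_n\to\sigma\in F_i$. Lower semicontinuity of the norm and Theorem \ref{thm:strong} give
\[
\|\pi_\tau(a)\|\leq\lim_n\|\pi_{\tau_n}(a)\|=\|\pi_\sigma(a)\|\qquad(a\in C^*(G)).
\]
So $I_\sigma\subseteq I_\tau$, and it is enough to prove that $\sigma=\tau$ on $Z_{i+1}$.

For any character $\chi$ and any $x\in G$ we have
\[
|\chi(x)|^2=\inf\big\{\chi(y^*y):y\in\operatorname{conv}\{gxg^{-1}:g\in G\}\big\}.
\]
Indeed, the vector of least norm in the $L^2$-closure of this convex set is central in the factor $\pi_\chi(G)''$, so it equals $\chi(x)1$. If $x\in Z_{i+1}$, then each $y^*y$ above lies in $\C[Z_i]$. Hence all characters in $F_i$ have the same modulus as $\tau$ on $Z_{i+1}$, and so does the limit $\sigma$.

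Write $\sigma=\int\chi\,d\nu(\chi)$ with $\nu$ carried by the characters in $F_i$. For $x\in Z_{i+1}$,
\[
\int|\chi(x)-\sigma(x)|^2\,d\nu(\chi)=\int|\chi(x)|^2\,d\nu(\chi)-|\sigma(x)|^2=0 .
\]
As $G$ is countable, some character $\chi$ agrees with $\sigma$ on $Z_{i+1}$. Then
\[
I_\chi\cap C^*(Z_{i+1})=I_\sigma\cap C^*(Z_{i+1})\subseteq I_\tau,
\]
so $\tau$ defines an invariant state on $C^*_{\pi_\chi}(Z_{i+1})$. By Corollary \ref{cor:relative}, $\tau=\chi=\sigma$ on $Z_{i+1}$.
\end{proof}

\section{The orbit method}

In this section $R=\Z[1/c!]$, and $\g$ is a \textbf{countable Lie algebra over $R$, nilpotent of class at most $c$}. It may have torsion and infinite rank. The group $G=\exp\g$ is the set $\g$ with the Campbell--Hausdorff product $X\cdot Y$. Powers in $G$ are multiples in $\g$, and conjugation by $Y$ is $\Ad Y=e^{\ad Y}$.

We recall Lazard's correspondence \cite{Lazard}, \cite[Chapter 10]{Khukhro}. Every nilpotent group of class at most $c$ with unique $p$-th roots for all primes $p\leq c$ comes from such a Lie algebra. The normal subgroups closed under these roots are exactly the ideals $\p$ of the $R$-algebra $\g$. For such $\p$, the group commutator of $G$ and $\p$ is the ideal $[\g,\p]$.

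The coadjoint action is the induced action of $G$ on the compact dual $\widehat\g$ of $(\g,+)$. We also use the nilpotent group $\widetilde G=(\g,+)\rtimes_{\Ad}G$.

The next lemma, and its use to compare two convolutions, come from the treatment of finite and profinite groups by Boyarchenko and Sabitova \cite{BS}.

\begin{lemma}\label{lem:KV}
There are Lie polynomials $\alpha,\beta$ over $R$ such that, for all $X,Y\in\g$,
\[
X\cdot Y=e^{\ad\alpha(X,Y)}X+e^{\ad\beta(X,Y)}Y .
\]
\end{lemma}

\begin{proof}
Work in the free nilpotent $R$-algebra of class $c$ on $X,Y$, with lower central series $(\gamma_k)$. The choice $\alpha=\beta=0$ works modulo $\gamma_2$. If $\alpha,\beta$ work modulo $\gamma_k$, the error has the form $[\alpha',X]+[\beta',Y]$ with $\alpha',\beta'\in\gamma_{k-1}$. Then $\alpha+\alpha'$ and $\beta+\beta'$ work modulo $\gamma_{k+1}$.
\end{proof}

Call an $\Ad$-invariant function $f:\g\to\C$ \emph{locally finite} if there are an ideal $\p$ and an additive character $\chi:\p\to\T$, trivial on $[\g,\p]$, such that
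\begin{itemize}
\item $f(X+Z)=f(X)\chi(Z)$ for all $X\in\g$ and $Z\in\p$, and
\item $f(X)=0$ unless $X$ has finite order modulo $\p$.
\end{itemize}

\begin{lemma}\label{lem:transfer}
A locally finite function is positive definite on $G$ if and only if it is positive definite on $(\g,+)$.
\end{lemma}

\begin{proof}
Dividing by $[\g,\p]$, we may assume that $\p$ is central. Then $X\cdot Z=X+Z$ for $Z\in\p$. The elements of finite order modulo $\p$ form an ideal, which is a directed union of subalgebras $\h\supseteq\p$ with $\h/\p$ finite. A function supported on a subgroup is positive definite exactly when its restriction to that subgroup is. So it suffices to prove the assertion for $f|_\h$.

Let $V$ be the finite dimensional space of functions $u$ on $\h$ with $u(X+Z)=u(X)\chi(Z)$ for $Z\in\p$. Put $u^*(X)=\overline{u(-X)}$ and
\[
(u\ast v)(W)=\sum_{X\cdot Y=W}u(X)v(Y),\qquad(u\star v)(W)=\sum_{X+Y=W}u(X)v(Y).
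\]
In both sums the pairs are counted modulo $(X,Y)\sim(X+Z,Y-Z)$ for $Z\in\p$. Each product makes $V$ a twisted group C*-algebra of a finite group. Its positive elements are the members of $V$ that are positive definite for the corresponding group law. The $\Ad(\h)$-invariant functions form a $*$-subalgebra $V_0$ for both products, and an element of $V_0$ is positive exactly when it is the square of a self-adjoint element of $V_0$. It is therefore enough to show that the products agree on $V_0$.

Define $\kappa:\h^2\to\h^2$ by
\[
\kappa(X,Y)=(e^{\ad\alpha(X,Y)}X,\ e^{\ad\beta(X,Y)}Y).
\]
Modulo $\gamma_{k+1}(\h)$, the difference $\kappa(X,Y)-(X,Y)$ depends only on $(X,Y)$ modulo $\gamma_k(\h)$. Induction on $k$ shows that $\kappa$ is injective. It commutes with translations by the finite index subgroup $\p^2$, so it is bijective. By Lemma \ref{lem:KV}, $\kappa$ carries the solutions of $X\cdot Y=W$ onto those of $X+Y=W$. It preserves $u(X)v(Y)$ when $u,v\in V_0$, so $u\ast v=u\star v$.
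\end{proof}

For a probability measure $\mu$ on $\widehat\g$ we write $\widehat\mu(X)=\int\xi(X)\,d\mu(\xi)$.

\begin{lemma}\label{lem:locfin}
Every character of $G$ is locally finite. So is $\widehat\mu$ for every ergodic $G$-invariant probability measure $\mu$ on $\widehat\g$.
\end{lemma}

\begin{proof}
Let $\tau$ be a character and $K=\pi_\tau(G)$. The center of $K$ consists of scalars; let $\p$ be its preimage in $G$. We claim that $K/Z_1(K)$ has no element of prime order $p\leq c$. Otherwise its center would have one, giving $x\in Z_2(K)\setminus Z_1(K)$ with $x^p$ central. Then $[g^p,x]=[g,x^p]=1$ for all $g\in K$. Every element of $K$ is a $p$-th power, so $x$ is central, a contradiction.

Hence $\p$ is an ideal. On $\p$ the function $\tau$ is a conjugation invariant homomorphism to $\T$, so it is trivial on $[\g,\p]$. Also $\tau(X\cdot Z)=\tau(X)\tau(Z)$ for $Z\in\p$, and $X\cdot Z=X+Z$ modulo $[\g,\p]$. This gives the first condition, and Lemma \ref{lem:vanish} gives the second.

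Now let $\mu$ be ergodic. Represent $\widetilde G$ on $L^2(\mu)$, with $G$ acting through the coadjoint action and $X\in\g$ acting as multiplication by $e_X(\xi)=\xi(X)$. Let $\p$ be the additive group of those $X$ for which $e_X$ is almost everywhere a constant $\chi(X)$. By ergodicity, $X\in\p$ if and only if $e_X$ is invariant. So Lemma \ref{lem:vanish} applies with $N=\g$, and $\widehat\mu$ satisfies both conditions. It remains to show that $\p$ is an ideal and that $[\g,\p]\subseteq\ker\chi$.

The $R$-span $\m_0$ of $\p$ is $\Ad$-invariant, hence an ideal, because $\ad Y=\log\Ad Y$. Put $\m_k=[\g,\m_{k-1}]$. For $k\geq1$, the group $\m_k$ is generated by the elements $\ad Y_1\cdots\ad Y_k(X)$ with $X\in\p$, since coefficients can be absorbed in $Y_1$. Modulo $\m_{k+1}$, such an element equals
\[
(\Ad Y_1-1)\cdots(\Ad Y_k-1)X\in\ker\chi .
\]
As $\m_c=0$, downward induction gives $\m_1\subseteq\ker\chi$. Thus $e_X$ is invariant for every $X\in\m_0$, and $\m_0=\p$.
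\end{proof}

\begin{theorem}\label{thm:orbit}
The closures of the coadjoint orbits partition $\widehat\g$, and each such closure $\mathcal O$ carries a unique invariant probability measure $\mu_{\mathcal O}$. The formula
\[
\tau_{\mathcal O}(X)=\int_{\mathcal O}\xi(X)\,d\mu_{\mathcal O}(\xi)
\]
defines a bijection from the orbit closures onto $\Ch(G)$. The map $\mathcal O\mapsto I_{\tau_{\mathcal O}}$ is a homeomorphism from the space of orbit closures, with the quotient topology, onto $\Prim C^*(G)$.
\end{theorem}

\begin{proof}
Let $M$ be the set of invariant probability measures on $\widehat\g$. By Bochner's theorem and Lemmas \ref{lem:transfer} and \ref{lem:locfin}, each of the compact convex sets $\Tr(G)$ and $\{\widehat\mu:\mu\in M\}$ contains the extreme points of the other. So they are equal, and $\mu\mapsto\widehat\mu$ is an affine homeomorphism from $M$ onto $\Tr(G)$.

Let $\mathcal O=\overline{G\xi}$. The natural representation $\pi$ of $\widetilde G$ on $\ell^2(G\xi)$ is irreducible, and $C^*_\pi(\g)=C(\mathcal O)$. By Corollary \ref{cor:relative}, $\mathcal O$ has a unique invariant probability measure, and this measure has full support. Since $G$ is amenable, it follows that $\mathcal O$ is minimal. So the orbit closures partition $\widehat\g$. The support of an ergodic measure contains a dense orbit, so the $\mu_{\mathcal O}$ are exactly the extreme points of $M$. Together with Theorem \ref{thm:main}, this gives both bijections.

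The closed sets of orbit closures correspond to the closed invariant sets $Y\subseteq\widehat\g$. Each $Y$ gives a closed face $M_Y=\{\mu\in M:\mu(Y)=1\}$, whose extreme points are the $\mu_{\mathcal O}$ with $\mathcal O\subseteq Y$. By Theorem \ref{thm:faces}, it remains to show that every nonempty closed face $F$ of $M$ has this form.

Let $\nu=\sum_{k\geq1}2^{-k}\nu_k$, where $(\nu_k)$ is dense in $F$, and let $Y$ be the support of $\nu$. Then $\nu\in F\subseteq M_Y$. Let $\widetilde F$ be the closed face of $\Tr(\widetilde G)$ consisting of the traces whose restriction to $C^*(\g)=C(\widehat\g)$ belongs to $F$. For $\mu\in M$, let $\widetilde\mu\in\Tr(\widetilde G)$ be the extension of $\widehat\mu$ by zero.

If $\mu\in M_Y$, then Lemma \ref{lem:fell} gives $I_{\widetilde\nu}\subseteq I_{\widetilde\mu}$. Since $\widetilde\nu\in\widetilde F$, Theorem \ref{thm:faces} for $\widetilde G$ shows that $\widetilde\mu\in\widetilde F$. Hence $\mu\in F$.
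\end{proof}

\section{A classification theorem for $C^*_\pi(G)$}

For finitely generated nilpotent $G$ and irreducible $\pi$, the algebra $C^*_\pi(G)$ has finite nuclear dimension \cite{EM}, satisfies the UCT \cite{EG} and has real rank zero \cite{Eckhardt}. We now remove finite generation. Let $\JS$ be the Jiang--Su algebra. For twisted group algebras, $\JS$-stability has been studied by Enstad and Vilalta \cite{EV} and by Omland \cite{Omland}. The next lemma is a version for arbitrary quotients of the criterion in \cite{EV}.

\begin{lemma}\label{lem:Z}
Let $H$ be finitely generated and nilpotent. If $B=C^*_\rho(H)$ has no nonzero finite dimensional representation, then $B$ is $\JS$-stable.
\end{lemma}

\begin{proof}
Suppose not, and choose a counterexample $\rho$ for which the subgroup $\rho^{-1}(\T1)$ is maximal. If some $z\in\rho(H)$ is central and not scalar, then $B$ is a $C(X)$-algebra over the spectrum $X\subseteq\T$ of $z$. Its fibers are $\JS$-stable by maximality. A separable $C(X)$-algebra with finite dimensional base and $\JS$-stable fibers is $\JS$-stable \cite[Theorem 4.6]{HRW}, a contradiction. So the center of $\rho(H)$ is scalar.

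We now cut down by central projections, as in \cite[\S4]{EG}. Let $N\trianglelefteq H$ consist of the elements whose image has a scalar power. It is finite modulo $\rho^{-1}(\T1)$, so $E=C^*_\rho(N)$ is finite dimensional. The minimal $H$-invariant central projections $q$ of $E$ are central in $B$ and sum to $1$.

A tracial state on $qB$, viewed as a trace on $H$, vanishes off $N$ by Lemma \ref{lem:vanish}. It is faithful on $qE$ by minimality of $q$, and hence on $qB$ by Lemma \ref{lem:fell}. Every nonzero quotient of $qB$ has a tracial state, so $qB$ is simple. It is infinite dimensional and has finite nuclear dimension \cite{EM}, so it is $\JS$-stable \cite{Winter}. Then $B$ is $\JS$-stable, again a contradiction.
\end{proof}

\begin{theorem}\label{thm:class}
Let $\pi$ be an infinite dimensional irreducible representation of a countable nilpotent group $G$. Then $A=C^*_\pi(G)$ is simple, nuclear and $\JS$-stable, has a unique trace and real rank zero, and satisfies the UCT. Two such algebras are isomorphic if and only if their invariants $(K_0,K_0^+,[1],K_1)$ are isomorphic.
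\end{theorem}

\begin{proof}
Identify $G$ with $\pi(G)$, so that $Z_1(G)$ consists of scalars. The algebra $A$ is nuclear because $G$ is amenable. By Theorem \ref{thm:main} it is simple with a unique trace $\tau$. Let $N\trianglelefteq G$ consist of the elements with a scalar power. By Lemma \ref{lem:vanish}, $\tau$ vanishes off $N$.

Let $H\leq G$ be finitely generated. Then $C^*_\pi(H\cap N)$ is finite dimensional and $H/(H\cap N)$ is torsion free, so $H=(H\cap N)\rtimes\Z\rtimes\cdots\rtimes\Z$. By \cite[\S3]{EG}, a trace $\sigma$ on a group $L\rtimes\Z$ that vanishes off $L$ satisfies $C^*_{\pi_\sigma}(L\rtimes\Z)\cong C^*_{\pi_\sigma}(L)\rtimes\Z$. As $\tau$ is faithful, we get
\[
C^*_\pi(H)\cong C^*_\pi(H\cap N)\rtimes\Z\rtimes\cdots\rtimes\Z .
\]
The bootstrap class of \cite{RS} is closed under crossed products by $\Z$ and countable inductive limits, so $A$ satisfies the UCT.

If $N=G$, then $A$ is a simple infinite dimensional AF algebra, so it is $\JS$-stable and has real rank zero. Suppose that $N\neq G$. A nilpotent group whose center has finite exponent itself has finite exponent. Hence $Z_2(G)/Z_1(G)$ does not have finite exponent. The scalars $[x,g]$ with $x\in Z_2(G)$ and $g\in G$ satisfy $[x,g]^k=[x^k,g]$. So they have no common finite exponent and their set is closed under powers. It is therefore dense in $\T$.

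Choose $x_n,g_n$ with $[x_n,g_n]\to\lambda1$, where $\lambda$ is not a root of unity. Let $x=(x_n)$ and $g=(g_n)$ in the ultrapower $A_\omega$. For finitely generated $H\leq G$, the group $\langle H,x,g\rangle$ is finitely generated and nilpotent. The C*-algebra it generates in $A_\omega$ has no nonzero finite dimensional representation, as one sees by taking determinants in $[x,g]=\lambda1$. By Lemma \ref{lem:Z} it is $\JS$-stable, so it contains approximately central unital copies of $\JS$. Letting $H$ increase to $G$ and reindexing, we obtain a unital copy of $\JS$ in $A_\omega\cap A'$. Hence $A$ is $\JS$-stable \cite{TW}.

If $[x,g]=e^{2\pi i\theta}$ with $x,g\in G$ and $0<\theta<1$, then Rieffel's construction gives a projection in $A$ of trace $\theta$ \cite{Rieffel,Elliott}. So $\tau(K_0(A))$ is dense in $\mathbb R$. For a simple, unital, exact, $\JS$-stable algebra with unique trace, this implies real rank zero \cite[\S7]{Rordam}.

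Finally, $A$ has finite nuclear dimension by \cite{SWW}, so it is classified by its Elliott invariant \cite[Corollary D]{TWW}. Since $\tau$ induces the only state on $K_0(A)$, that invariant reduces to ordered K-theory.
\end{proof}

\begin{remark}
The character in Theorem \ref{thm:main} can be read off from any irreducible representation $\pi$ with the given kernel. If $G$ is countable and $(F_n)$ is a left F{\o}lner sequence in $G$, then
\[
\Big\|\frac1{|F_n|}\sum_{g\in F_n}\pi(gxg^{-1})-\tau(x)1\Big\|\longrightarrow0\qquad(x\in G).
\]
Otherwise, averaging states that witness the failure and taking a weak* cluster point would produce a second trace on $C^*_\pi(G)$.
\end{remark}

\end{document}
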